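# Planar posets have bounded Boolean dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Boolean dimension of posets with planar cover graphs is bounded by an absolute constant. This answers a question of Nešetřil and Pudlák from 1989. It follows that planar digraphs have reachability labels of O(log n) bits, which is optimal up to a constant factor and improves Thorup's O(log² n) bound. Both results extend to every fixed surface.

## 1. Introduction

The *dimension* of a finite poset P is the least number of linear orders whose intersection is P. The *Boolean dimension* bdim(P) is the least d for which there are linear orders L₁,…,L_d on P, not necessarily linear extensions, and a Boolean function φ such that

$$x\le y \text{ in } P\iff \varphi\big([x\le_{L_1}y],\dots,[x\le_{L_d}y]\big)=1 .$$

Clearly bdim(P) ≤ dim(P). Kelly [10] showed that posets with planar diagrams have unbounded dimension. In 1989, Nešetřil and Pudlák [13] asked whether they have bounded Boolean dimension.

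**Previous results.** The known upper bounds for general planar posets all grow with some parameter.

- Every n-element poset has Boolean dimension O(log n) [13].
- Joret, Micek and Wiechert [9] proved dim ≤ 192h+96 for planar diagrams of height h.
- Let s be the order of the largest standard example in the poset. Blake, Hodor, Micek, Seweryn and Trotter proved dim = O(s⁸) for planar cover graphs [1] and dim ≤ 96s+672 for planar diagrams [2].

Constant bounds on Boolean dimension were known for spherical posets with a least element [5] and for cover graphs of bounded treewidth [7]. Blake, Micek and Trotter [3] proved bdim ≤ 10 for posets with a planar cover graph and a unique minimal element. Local dimension, another relaxation of dimension, is unbounded for planar posets [4].

A related question is whether planar digraphs admit reachability labels of O(log n) bits. The best known bound was Thorup's O(log² n) [16]. Holm, Rotenberg and Thorup [8] gave a linear-space reachability oracle, but it is not a labeling scheme. Both questions are listed as open in the October 2026 revision of [3].

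**New results.** We answer both questions.

**Theorem 1.** *There is an absolute constant d such that every poset with a planar cover graph has Boolean dimension at most d.*

**Corollary 2.** *The vertices of every n-vertex planar digraph can be given labels of O(log n) bits so that whether u reaches v is determined by the labels of u and v alone.*

*Proof.* Contract the strong components. Reachability becomes a poset with a planar cover graph. Label each vertex with the positions of its component in the d orders and with the table of φ. ∎

This is optimal up to a constant factor, since the vertices of a directed path need distinct labels.

**Theorem 3.** *For all g and k, Theorem 1 and Corollary 2 hold, with constants depending on g and k, for graphs that have Euler genus at most g after deleting at most k vertices.*

The proof of Theorem 1 is self-contained. The constant it gives is very large, and we do not optimize it.

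**Outline.** The core is a statement about two laminar families of intervals (Section 3). We then describe the sets of boundary vertices that can be reached in a digraph drawn in a disc. Together these two results decide reachability into a tree (Section 5). Section 6 passes from a tree to the set of all vertices reachable from one vertex, and Section 7 passes to the whole graph.

Several tools come from earlier work. Unfolding is due to Streib and Trotter [15], and a version appears in [16]. Leftmost paths, shadows and the parity of their nesting depth come from [11, 3, 1]. Linear orders that decode information at a common ancestor in a tree are used in [7, 12]. The main new ingredients are Lemmas 6, 7 and 11.

**Conventions.** All graphs are finite, and from now on all digraphs are acyclic. We write a ⇝ b if there is a directed path, possibly trivial, from a to b. For a vertex or vertex set S, let U(S) be the set of vertices reachable from S, and D(S) the set of vertices that reach S. A set S is an *up-set* if U(S)=S, and a *down-set* if D(S)=S. In a rooted tree, each node counts as its own ancestor and descendant.

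Two disjoint subsets of a linear order *cross* if there are z₁<z₂<z₃<z₄ belonging to them alternately. If a graph is drawn in a disc, then disjoint connected subgraphs meet the boundary in sets that do not cross.

## 2. Simple relations

A relation R ⊆ V×V on a finite set has *complexity at most c* if there are a colouring κ: V→{1,…,c} and functions h₁,…,h_c: V→ℝ such that whether (x,y)∈R depends only on κ(x), κ(y) and the signs of the numbers h_j(x)−h_j(y). The sign may be zero.

We call a relation *simple* if its complexity is bounded by an absolute constant, independent of the instance under discussion.

**Lemma 4.** *If R has complexity at most c, there are 6c linear orders on V such that, for x≠y, the relative positions of x and y in these orders determine whether (x,y)∈R. In particular, a partial order of complexity at most c has Boolean dimension at most 6c+2.*

*Proof.* Given a function h, sort V by h twice, breaking ties in opposite ways. For x≠y, these two orders determine the sign of h(x)−h(y).

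Apply this to each h_j and to two more functions per colour. One is the indicator of the colour. The other is positive and injective on that colour class and zero elsewhere. Their signs tell which of x and y have that colour. Finally, any linear order together with its reverse detects x=y. ∎

**Lemma 5.** *Each of the following operations turns relations of complexity at most c into a relation of complexity bounded in terms of c.*

1. *Union or intersection of two relations, complement, and converse.*
2. *Pullback: given ψ: W→V, form {(x,y) : (ψ(x),ψ(y))∈R}.*
3. *Disjoint union: take the union of any number of relations defined on pairwise disjoint subsets of V.*
4. *Substitution: let V be a set of leaves of a rooted tree, and let each internal node t carry a relation R_t on its children. Relate distinct x,y∈V if (x_t,y_t)∈R_t, where t is their lowest common ancestor and x_t,y_t are the children of t leading to x,y.*

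*Proof.* Parts 1 and 2 are immediate. For part 3, add a function giving the index of the subset. There are only boundedly many decision rules for a given c, so the colour of an element can record the rule used in its subset.

For part 4, Lemma 4 describes each R_t on distinct children by m=6c linear orders and a Boolean function φ_t. Using the j-th order at every node gives a lexicographic order of the leaves. It compares x,y exactly as the j-th order at t compares x_t,y_t.

It remains to recover φ_t. For each w∈{0,1}^m, form one more lexicographic order. At a node t it uses the first order if φ_t(w)=1, and the reverse of the first order otherwise. Comparing it with the first lexicographic order reveals φ_t(w) at the lowest common ancestor. ∎

A *two-sided* relation is a subset of A×B with A and B disjoint, viewed as a relation on A∪B. For two-sided relations, the test f(a)<g(b) is simple for arbitrary functions f and g, because f and g combine into one function on A∪B. Likewise, we may pull back along separate maps on the two sides. We use these two freedoms only for disjoint sides. Conditions on x alone or on y alone are always simple.

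## 3. Intervals and forests on a line

Let Z⊂ℝ be finite. A *left system* on Z is a family of intervals A_z=[α_z,z], with α_z<z, any two of which are nested or disjoint. A *right system* is such a family of intervals B_z=[z,β_z], with β_z>z. Thus, for z,w∈Z,

$$w\in A_z\Rightarrow A_w\subseteq A_z,\qquad w\in B_z\Rightarrow B_w\subseteq B_z .$$

**Lemma 6.** *Let (A_z) be a left system and (B_z) a right system on Z. Let V⊂ℝ be a finite set containing no endpoint of these intervals. Then the relation*

$$\{(x,y)\in V^2:\ x\in A_z\text{ and }y\in B_z\text{ for some }z\in Z\}$$

*is simple.*

*Proof.* Call α_z, z and β_z the *marks* of z. For P⊆Z, let R_P be the relation defined in the same way using only witnesses z∈P. It makes sense on any finite set of unmarked points.

**Step 1: if some mark c lies in B_z for all z∈P, then R_P is simple.**

Let f(x) be the least z∈P with x∈A_z, or ∞ if there is none. The intervals B_z with z∈P shrink as z increases. So (x,y)∈R_P exactly when f(x) is finite and f(x)<y<β_{f(x)}. This forces x<c.

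For x<c<y, the condition is a two-sided comparison. For x,y<c, it reads f(x)<y, and we claim that this is equivalent to

$$x<y\quad\text{and}\quad f(x)<f(y).$$

Indeed, f(x)<y gives x<f(x)<y<f(y). On the other hand, if x<y<f(x)<∞, then y∈A_{f(x)}, so f(y)≤f(x).

This proves Step 1. By symmetry, R_P is also simple if some mark lies in A_z for all z∈P.

**Step 2: a tree of intervals, and groups.**

We build a rooted tree of open intervals from the top down, starting with ℝ. At a node I that contains a mark, we choose between 1 and 97 marks in I, one after another, and call them *cuts*. The children of I are the components left after removing these cuts. Step 3 specifies the choice. Eventually every mark becomes a cut.

Let c(z) be the first cut ever chosen in [α_z,β_z]. Give z *type B* if c(z)∈B_z, and *type A* otherwise. A *group* is a class of elements of Z with the same cut and the same type. Its *home* is the node at which that cut was chosen.

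Each node is home to at most 194 groups. The home of the group of z contains [α_z,β_z], since its finite endpoints are earlier cuts. By Step 1, R_P is simple for every group P.

*Distinct groups of the same type do not cross.* By symmetry, consider type B. Suppose z₁<z₂<z₃<z₄, with c(z₁)=c(z₃)=c and c(z₂)=c(z₄)=c′. Since z₃≤c and z₄≤c′, we have z₂∈B_{z₁} and z₃∈B_{z₂}. Hence B_{z₁}⊇B_{z₂}⊇B_{z₃}. Both B_{z₁} and B_{z₂} therefore contain both c and c′. The definition of c(z) now gives c=c′.

A group is *active* at a node I if I is a descendant of its home and contains a mark of one of its elements. The nodes at which a group is active form a subtree rooted at its home.

**Step 3: the cuts can be chosen so that at most 758 groups are active at each node.**

Call a group *old* at I if its home is a proper ancestor of I. Let k(I) be the number of old groups active at I. Let j(I) be the number of old groups having an element in I.

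For each type, form three lists from the elements z of old groups of that type. Each list is sorted by z, and each entry has a *location* in I:

- (i) those with z∈I, located at z;
- (ii) those with z to the right of I and α_z∈I, located at α_z;
- (iii) those with z to the left of I and β_z∈I, located at β_z.

Along each of these six lists the locations are weakly monotone. For (ii) and (iii), this holds because the intervals concerned all contain the same endpoint of I, and so are nested.

Consider a list involving q≥1 groups. Divide it into *runs*, that is, maximal blocks of consecutive entries from one group. Since the groups do not cross, there are at most 2q−1 runs. This is the standard bound for Davenport–Schinzel sequences of order 2. (Some group occurs in only one run. Delete it and use induction.)

Put ℓ=⌈q/8⌉, and cut at the location of the first entry of runs 1, ℓ+1, 2ℓ+1, and so on. This uses at most 16 cuts. By monotonicity, each child of I contains locations from at most ℓ≤q/8+1 runs.

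Do this for all six lists, and also cut at an arbitrary mark in I to ensure progress. This uses at most 97 cuts. Every child I′ of I then satisfies

$$j(I')\le 194+\frac{j(I)}8+2,\qquad k(I')\le 194+j(I)+\frac{k(I)}4+4 .$$

The term 194 counts groups with home I. In the second inequality, j(I) counts the old groups with an element in I. Any other group that is old at I and active at I′ has a location in I′ from a list (ii) or (iii).

Induction from the root gives j≤224 and k≤564. So at most 564+194=758 groups are active at any node.

**Step 4: assembly.**

Colour the groups greedily, in order of the depth of their homes, so that groups of the same colour have disjoint active subtrees. If two such subtrees meet, then the root of the later one lies in the earlier one. Hence 758 colours suffice. It is enough to show that the union of the R_P over the groups of one colour is simple.

Attach each point of V as a child of the smallest interval of the tree that contains it. For each group P of the chosen colour, contract its active subtree to a single node t_P. Identify a contracted node with its top interval.

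Suppose z∈P witnesses (x,y)∈R_P. Then x and y lie in the home of P, and x<z<y. So P is active at the lowest common ancestor of x and y in the original tree. In the contracted tree, their lowest common ancestor is therefore t_P.

No child of t_P contains a mark of an element of P. So, for x and y below t_P, whether (x,y)∈R_P depends only on the children containing them. Choosing an unmarked point in each child shows that the resulting relation on the children is a pullback of R_P, and hence is simple. Put the empty relation at all other nodes and apply substitution. ∎

We need a version of Lemma 6 for paths in forests. A *right forest* on Z is a partial parent map p: Z→Z such that p(z)>z and there is no configuration z<w<p(z)<p(w). A *left forest* is the mirror image.

A *segment* of a forest is a set {z,p(z),…,p^k(z)}. A *ray* is a segment that ends at a root. The empty set counts as both.

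The edges of such a forest can be drawn as non-crossing semicircles above the line, so its components do not cross. In a right forest, the definition also gives:

(∗) If v<w<p(v), then all descendants of w lie in (v,w], and p(w)≤p(v) if w has a parent.

A family of subsets of Z is *k-tame* if there are k right forests and k left forests on Z such that every member is the union of one segment from each right forest and one ray from each left forest. *Tame* means k-tame for an absolute constant k.

**Lemma 7.** *Let (Z(a))_{a∈A} be a tame family, and let (B_z) be a right system on Z. Let Y⊂ℝ be a finite set containing no endpoint of the system. Then the two-sided relation between A and Y given by y∈⋃_{z∈Z(a)}B_z is simple.*

*Proof.* It suffices to treat the nonempty segments of one right forest, and the nonempty rays of one left forest.

**Segments of a right forest.** Let d(z) be the least descendant of z. Put A_z=[d(z)−ε,z], where ε>0 is sufficiently small.

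These intervals form a left system. Indeed, suppose d(z′)≤z<z′. The path from d(z′) to z′ either contains z or has an edge with v<z<p(v). In both cases d(z′)≤d(z), by (∗) in the second case.

Let σ={z₁<⋯<z_k} be a segment, and put x=z₁−ε/2. By (∗), an element z≤z_k satisfies x∈A_z exactly when z∈σ. So for y<z_k, the required relation is that of Lemma 6 for the pair (x,y). For y>z_k, it is the comparison y<max_{z∈σ}β_z.

**Rays of a left forest.** Now let d(z) be the greatest descendant of z. If z lies in the component F, then F∩[z,d(z)] is exactly the set of descendants of z. To see this, take an element of F lying under an edge of the path from d(z) to z. By the mirror image of (∗), its path to the root of F passes through the left end of that edge.

Thus the ray starting at r∈F is

$$\rho=\{z\in F:\ z\le r\le d(z)\}.$$

Call z *short* if β_z<d(z). For the elements z∈ρ that are not short, the intervals B_z all contain r. Their union is empty or an interval, so two comparisons test membership in it.

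Let F* consist of the short elements of F whose intervals B_z are maximal among those of short elements of F. These intervals are pairwise disjoint. If w∈ρ is short, then B_w⊆B_z for some z∈F*. Then w∈[z,d(z)], so z∈ρ. It therefore remains to test whether y∈B_z for some z∈ρ∩F*.

A *gap* of F is an open interval between consecutive elements of F. The remaining test is the conjunction of two conditions.

- (a) y∈B_z for some z∈F*.
- (b) y lies in a gap of F, and the last element z of F* before this gap exists and satisfies z≤r≤d(z).

Indeed, if z witnesses (a), then z<y<d(z), and z is the last element of F* before y.

The sets F* do not cross. Joining consecutive elements within each of them gives a right forest in which every F* is a segment. So (a) is simple by the first case.

For (b), build a tree with a dummy root. The children of a component are its gaps and its rays. The parent of a component, or of a point y, is the smallest gap containing it, or the root if there is none. Since components do not cross, a point is a descendant of a gap exactly when it lies in that gap.

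At a component F, relate the ray starting at r to a gap if the element z determined by that gap satisfies z≤r≤d(z). This is a simple two-sided relation. Substitution, with the empty relation at other nodes, gives (b). ∎

## 4. Three tools

### Unfolding

Let G be a connected digraph and v₀ a sink. Put S₀={v₀}. Put S_i=D(S_{i−1}) for odd i, and S_i=U(S_{i−1}) for even i≥2. The *layers* are L₀=S₀ and L_i=S_i∖S_{i−1}.

**Lemma 8.** *The layers partition V(G). Each S_i induces a connected graph, and is a down-set for odd i and an up-set for even i. Every directed path either stays in one layer, or starts in an odd layer and moves exactly once, to an adjacent even layer.*

*Proof.* The statements about S_i follow from the definition. Suppose u∈L_i is adjacent to v∉S_i. If i is even, the edge is directed from v to u. If i is odd, it is directed from u to v. In both cases v∈L_{i+1}. The remaining statements follow. ∎

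### Shadows

A *rooted plane digraph* is a plane digraph H with a vertex r on its outer face from which every vertex is reachable. Fix an imaginary edge entering r from the outer face.

For directed paths P and Q starting at r, write P≺_L Q if P is a proper prefix of Q, or if Q turns further left at their first divergence. Here "further left" means earlier in clockwise order after the incoming edge. This is a linear order. Define ≺_R symmetrically, using counterclockwise order.

Let W_L(b) be the ≺_L-greatest path from r to b, and W_R(b) the ≺_R-greatest. A prefix of a greatest path is the greatest path to its own endpoint. So the paths W_L(b) form a spanning tree T_L directed away from r. Likewise, the paths W_R(b) form a spanning tree T_R.

Let H_b be the subgraph induced by the vertices that reach b in H. The *shadow* Sh(b) is the complement in the plane of the open outer face of H_b.

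**Lemma 9.** *For every b there is a vertex t(b) of H_b, called its tip, such that the boundary walk of the outer face of H_b consists of W_L(t(b)), with that face on its left, and W_R(t(b)), with that face on its right. Moreover:*

1. *Sh(t(b))=Sh(b), and Sh(b) determines t(b).*
2. *If a vertex v of H lies in Sh(b), then Sh(v)⊆Sh(b).*

*Proof.* The case b=r is trivial, with t(r)=r. Otherwise, H_b has the unique source r and the unique sink b. Suppose it has n vertices, m edges and f faces.

Call a corner a *switch* if its two edges both enter or both leave its vertex. By acyclicity, every face has at least two switches. Every vertex other than r and b has at least two corners that are not switches. There are 2m=2f+2(n−2) corners in total, so every face has exactly two switches.

One switch of the outer face is at r. Hence its boundary consists of two directed paths from r to a vertex t(b). One of them always takes the leftmost edge of H_b, and the other the rightmost. So they are W_L(t(b)) and W_R(t(b)).

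This boundary lies in H_{t(b)}⊆H_b, and t(b) is its unique sink. This gives part 1.

For part 2, consider a directed path from r to v. Once it leaves H_b it never returns. Its remaining part therefore lies in the face of H_b containing v, which is bounded. Thus H_v⊆Sh(b), and so Sh(v)⊆Sh(b). ∎

### Walking around a tree

Let T be a rooted tree in a plane graph. Let E be a set of edges, each with exactly one end in T. Take a thin disc Δ around T. Remove from ∂Δ a point beside the root, and identify the rest with ℝ, in either direction. Identify each e∈E with the point at which it crosses ∂Δ.

**Lemma 10.** *There are a left system (A_e), a right system (B_e), and points y_v for v∈T, none of them an endpoint, with the following property. The end of e in T is an ancestor of v exactly when y_v∈A_e∪B_e.*

*Proof.* For w∈T, let I_w be a closed interval corresponding to the part of ∂Δ around the subtree at w. These intervals are nested according to ancestry, and are otherwise disjoint. The edges of E at w cross ∂Δ in the interior of I_w and outside the intervals of the children of w. Choose y_w to be a further point of this kind.

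For each edge e at w, split I_w at e into A_e and B_e. If e′∈B_e, then e′ is attached to a descendant of w, so B_{e′}⊆B_e. The same holds for the intervals A_e. ∎

## 5. Reachability into a tree

**Lemma 11.** *Let G be a digraph drawn in a closed disc, meeting the boundary exactly in a set Z of sinks. Order Z along the boundary, from any starting point and in either direction. Then the family of sets Z(a)=U(a)∩Z, for a∈V(G), is tame.*

*Proof.* We use three observations.

- The memberwise union of a k-tame family and a k′-tame family is (k+k′)-tame.
- The intervals of a linear order are segments of one right forest.
- Right forests on pairwise disjoint, non-crossing sets combine into one right forest. The same holds for left forests.

By the last observation, we may assume that G is connected and Z is nonempty.

Unfold G from the first element z₀ of Z. All sinks lie in even layers. One forest with no edges accounts for z₀.

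For even i≥2, let C be a component of G[L_{i−1}∪L_i∪L_{i+1}], and put Z_C=Z∩C⊆L_i. By Lemma 8, every vertex that reaches Z_C lies in C. For i in a fixed residue class modulo 4, these components are pairwise disjoint, so the sets Z_C do not cross. It therefore suffices to show that the sets Z(a)∩Z_C, for a∈C, form a tame family on Z_C.

**Vertices a∈L_i∪L_{i+1}.** We claim that Z(a)∩Z_C is an interval of Z_C. Otherwise there are z<z′<z″ in Z_C with z,z″∈U(a) and z′∉U(a).

The down-set S_{i−1} is disjoint from U(a). So is a directed path from S_{i−1} to z′. Their union is connected and contains z₀ and z′. But U(a) is connected and contains z and z″. This contradicts planarity.

**Vertices a∈L_{i−1}.** Move the vertices of S_{i−2} other than z₀ off the boundary of the disc, and contract S_{i−2} onto z₀. Let H be the subgraph induced by L_{i−1}∪{z₀}, with all edges reversed. It is a plane digraph rooted at z₀. Let its imaginary edge come from outside the disc.

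Let E be the set of edges of G from L_{i−1} to L_i whose heads reach Z_C. Each of them lies in the outer face of H, because its head is joined to the boundary of the disc by a path avoiding H.

If a reaches the tail of e∈E, then this tail lies in H_a, and hence on the boundary of the outer face of H_a. By Lemma 9, a reaches the tail of e exactly when that tail is an ancestor of t(a) in T_L or in T_R.

We treat the two trees separately. Let T be one of them. Apply Lemma 10 to T and E, cutting ∂Δ at the imaginary edge. For z∈Z_C, let N(z)⊆E be the nonempty set of edges whose heads reach z. It suffices to prove that the sets

$$\{z\in Z_C:\ y\in A_e\text{ for some }e\in N(z)\},\qquad y\in\mathbb R, \tag{1}$$

form a tame family, and likewise with B_e in place of A_e. We show that each set (1) is the union of an interval and a ray of one fixed right forest. The mirror argument for (B_e) gives an interval and a ray of one fixed left forest.

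Slitting the disc along T gives a disc with E and Z_C on disjoint boundary arcs. Choose the direction in Lemma 10 so that the boundary meets E in increasing order and then Z_C in decreasing order.

If e<e′ and z<z′, then a path from e to z′ and a path from e′ to z must meet. Exchanging their final parts gives

$$e\in N(z'),\ e'\in N(z)\quad\Longrightarrow\quad e\in N(z),\ e'\in N(z'). \tag{2}$$

By (2), both min N(z) and max N(z) are nondecreasing in z. Moreover, N(z) is an interval of E. Indeed, an edge between two members of N(z) reaches some element of Z_C, and (2) then shows that it reaches z.

Define λ(z)=min N(z) and the nonempty half-open real interval

$$J_z=\Big[\min_{e\in N(z)}\alpha_e,\ \lambda(z)\Big).$$

*If z<z′ and J_z meets J_{z′}, then J_z⊆J_{z′}.* To see this, let e∈N(z) and e′∈N(z′) attain the two minima. Then A_e meets A_{e′}. If e≤e′, then A_e⊆A_{e′}. If e>e′, then e′<e≤max N(z)≤max N(z′), so e∈N(z′). In both cases α_{e′}≤α_e. Also λ(z)≤λ(z′), which proves the claim.

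Let p(z) be the least z′>z with J_z⊆J_{z′}, if there is one. This defines a right forest. Indeed, if z<w<p(z), then J_w and J_{p(z)} both contain the points just to the left of λ(w), so p(w)≤p(z). By the claim, {z : x∈J_z} is a ray of this forest for every real x.

Finally, fix y. If no A_e contains y, the set (1) is empty. Otherwise let e₁ be the least e with y∈A_e. Then y∈A_e exactly when e₁∈A_e. Since each N(z) is an interval, the set (1) equals

$$\{z:\ e_1\in N(z)\}\ \cup\ \{z:\ e_1\in J_z\}.$$

The first set is an interval of Z_C by monotonicity, and the second is a ray. ∎

**Proposition 12.** *Let G be a planar digraph, and let T⊆G be a tree directed away from its root. Suppose that every edge with tail in T belongs to T. Then the two-sided relation a⇝b, for a∉T and b∈T, is simple.*

*Proof.* Draw G on the sphere. Apply Lemma 10 to T and the set E of edges entering T. Outside Δ we have a digraph drawn in a disc, in which we regard the points of E as sinks on the boundary. Let Z(a) be the set of these sinks reachable from a. Then

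$$a\rightsquigarrow b\iff y_b\in\bigcup_{e\in Z(a)}A_e\quad\text{or}\quad y_b\in\bigcup_{e\in Z(a)}B_e .$$

By Lemma 11, the family (Z(a)) is tame for both directions of the line. Apply Lemma 7 to (B_e), and to (A_e) after reflecting the line. ∎

## 6. Reachability into U(s)

**Proposition 13.** *Let s be a vertex of a planar digraph G, and put K₀=U(s)∖{s}. Then the relation {(a,b) : a⇝b and b∈K₀} on V(G) is simple.*

Assume K₀≠∅, and draw G with s on the outer face. We first decompose K₀ along its shadows.

### Cells

A *cell* is a nonempty up-set K of G together with a vertex r=r_K∉K such that H=G[K∪{r}], in the inherited drawing, is a plane digraph rooted at r. For example, K₀ is a cell with root s. Reachability between vertices of H is the same in H as in G.

Fix a cell K, and compute shadows and tips in H. For every vertex a of G and every vertex b of H:

(†) If a does not reach t(b) and U(a) meets Sh(b), then U(a) lies in the interior of Sh(b).

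This holds because G[U(a)] is connected, and every vertex on the boundary of Sh(b) reaches t(b).

Let X=X(K) be the set of vertices x of H with t(x)=x. It contains r and all tips. For x∈X, put

$$K_x=\{b\in V(H)\setminus\{x\}: t(b)=x\}=\{b\in V(H)\setminus\{x\}: x\rightsquigarrow b,\ b\in \mathrm{Sh}(x)\}. \tag{3}$$

The two descriptions agree by Lemma 9. We have K_r=∅, and K is the disjoint union of X∖{r} and the sets K_x.

If x⇝a, a≠x, and U(a) meets K_x, then (†) and (3) give U(a)⊆K_x. Therefore K_x is an up-set, and every directed path from x to K_x stays in K_x∪{x}. In particular, X is a down-set of H.

The graph G[K_x∪{x}] lies in Sh(x), so x is on its outer face. Hence each nonempty K_x is a cell with root x. We call these cells the *children* of K. They are pairwise disjoint proper subsets of K.

**Lemma 14.** *For every cell K, the relation P_K={(a,b) : a⇝b and b∈X(K)} on V(G) is simple.*

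*Proof.* We first show that, for v,b∈X,

$$v\in\mathrm{Sh}(b)\iff W_L(v)\preceq_L W_L(b)\ \text{ and }\ W_R(v)\preceq_R W_R(b). \tag{4}$$

This is trivial for b=r, so assume b≠r.

Suppose v∈Sh(b). Then W_L(v)⊆Sh(b), so W_L(v) cannot turn left off W_L(b). Nor can it properly extend W_L(b): that would give Sh(v)=Sh(b), and hence v=b. The same holds on the right.

Suppose v∉Sh(b). Take a directed path in H from r to v. Let Q be its part starting at its last vertex w in H_b. Then Q leaves w through a corner of the outer face of H_b. So w=b, or Q leaves W_L(b) to the left, or Q leaves W_R(b) to the right. Follow the corresponding boundary path to w, and then follow Q. This gives a path to v that is greater than that boundary path, so the right side of (4) fails.

By (4), the relation v∈Sh(b) on X is simple.

We may ignore vertices a that do not reach X. An *entry* of a is the first vertex in X on some directed path from a to X. Choose one entry v(a) for each a. Note that v(a)=a for a∈X. Put

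$$M(a)=\max_{w\in U(a)\cap X}|X\cap \mathrm{Sh}(w)| .$$

We claim that, for b∈X, we have a⇝b exactly when at least one of the following holds.

- (a) v(a)∈Sh(b) and M(a)≥M(b).
- (b) a∉X, and some entry of a lies on W_L(b) or W_R(b).

Suppose a⇝b. Then M(a)≥M(b). If a∈X, then (a) holds. Otherwise, consider the union of all directed paths from a that stop at their first vertex in X. It is connected and meets H_b. If (b) fails, it avoids the boundary of Sh(b). It then lies inside Sh(b), so (a) holds.

Conversely, (b) clearly implies a⇝b. Suppose that (a) holds and a does not reach b. By (†), U(a)⊆Sh(b). Each w∈U(a)∩X is different from b, so Lemma 9 gives Sh(w)⊆Sh(b) and b∉Sh(w). Hence M(a)<|X∩Sh(b)|≤M(b), a contradiction. This proves the claim.

Condition (a) is simple. It combines the pullback of (4) along the single map v with a comparison of values of the single function M.

For (b), recall that X is a down-set of H, so T_L[X] is a tree. Delete from G all edges with tail in X except those of this tree. In the resulting digraph, a vertex a∉X reaches b∈X exactly when some entry of a lies on W_L(b). This relation is simple by Proposition 12. The same applies to W_R(b). ∎

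### Proof of Proposition 13

Starting from K₀ and repeatedly taking children gives a rooted tree of cells. Call a vertex a *partial* on a cell K if U(a) meets K but a does not reach r_K. If a is not partial on K, then

$$a\rightsquigarrow b\iff a\rightsquigarrow r_K\qquad\text{for all }b\in K. \tag{5}$$

**Claim A.** *A vertex is partial on at most one child of any cell.*

Suppose a is partial on the children K_x and K_y. By (†), U(a)⊆Sh(x). Some b∈U(a) lies in K_y, so Sh(y)=Sh(b)⊆Sh(x). By symmetry the two shadows are equal, so x=y.

**Claim B.** *Let K′ be a child of K, and K″ a child of K′. If a is partial on K″, then U(a)∩K⊆K′.*

Let x=r_{K′}. Let Σ be the shadow of r_{K″} computed in G[K′∪{x}]. Then Σ⊆Sh(x), where Sh(x) is computed in H=G[K∪{r_K}].

By (†), U(a) lies in the interior of Σ. The vertex r_K does not, since it is on the outer face of H. So a directed path in H from r_K to a vertex b∈U(a)∩K meets the boundary of Σ before reaching b. All vertices of that boundary are reachable from x. Thus x⇝b and b≠x. Since b∈Sh(x), equation (3) gives b∈K′. This proves Claim B.

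Ignore the vertices that do not reach K₀. For each remaining vertex a, let K(a) be the deepest cell containing U(a)∩K₀. By Claim B, a is not partial on any grandchild of K(a). For b∈K₀, the cell K(b) is the deepest cell containing b, so b∈X(K(b)).

It suffices to treat pairs of distinct vertices (a,b) for which the depth of K(a) has a fixed parity. Form a new tree on the cells of that parity. In it, the children of a cell K are of three kinds:

1. the vertices v with K(v)=K;
2. the vertices v for which K(v) is a child of K in the original tree;
3. the grandchildren of K in the original tree.

Attach everything still without a parent to a dummy root, which carries the empty relation.

If K(a)=K and a⇝b∈K₀, then b∈K. So K is the lowest common ancestor of a and b in the new tree, and a is a child of kind 1. By substitution, it suffices to decide a⇝b by a simple relation on the children of K whose first argument is of kind 1.

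If b is of kind 1, use P_K.

Otherwise, b lies in an original child K′ of K. If b is of kind 2, put b′=b. If b lies in a grandchild K″, put b′=r_{K″}. In both cases b′∈K′∩X(K′), and b′ depends only on the child of K leading to b in the new tree. By (5), a⇝b is equivalent to a⇝b′. This in turn is equivalent to

$$(a,r_{K'})\in P_K\quad\text{or}\quad\big(a\text{ is partial on }K'\text{ and }(a,b')\in P_{K'}\big).$$

Here the two sides are disjoint: one consists of children of kind 1, and the other of kinds 2 and 3. The first alternative is a pullback of P_K. By Claim A, the second is a disjoint union, over K′, of pullbacks of the relations P_{K′}. Both are simple by Lemma 14. ∎

## 7. Proof of Theorem 1

Direct each edge of the cover graph towards its larger end. By Lemma 4, it suffices to show that reachability in a planar digraph G is simple. By disjoint union, we may assume that G is connected.

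Unfold G from a sink. Let R_i consist of the pairs a⇝b in L_i∪L_{i+1} with at least one end in L_i. By Lemma 8, reachability is the union of the R_i. The relation R₀=(L₀∪L₁)×L₀ is simple.

For even i≥2, contract the connected down-set S_{i−1} to a vertex s. The result is planar and acyclic, and reachability between the other vertices is unchanged. Moreover, U(s)∖{s}=L_i. By Lemma 8, R_i consists of the pairs a⇝b in L_i∪L_{i+1} with b∈L_i. So R_i is simple by Proposition 13.

For odd i, apply the same argument with all edges reversed.

The relations R_i with i even are defined on pairwise disjoint sets, and so are those with i odd. Lemma 5 shows that their union is simple. ∎

## 8. Proof of Theorem 3

In this section, constants may depend on g and k. We will delete a bounded number of directed paths. This needs care, because the test for reachability through a path has the form f(a)≤e(b), which compares two different functions on the same set.

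**Lemma 15.** *Let G be a digraph embedded in a surface of Euler genus at most g, and let Q be a directed path in G. There is a relation of complexity bounded in terms of g that is contained in ⇝ and contains all pairs (a,b) with a⇝q⇝b for some q∈Q.*

*Proof.* Number the vertices of Q in order. Let e(v) be the last vertex of Q that reaches v, or −∞ if there is none. Let f(v) be the first vertex of Q reachable from v, or ∞ if there is none. The pairs to be covered are those with f(a)≤e(b).

We colour the vertices with boundedly many colours. Between different colours this test is two-sided, so only pairs of the same colour need attention.

Use one colour for Q, one for the vertices with f=∞, and one for the remaining vertices with e=−∞. The test is simple within each of these classes.

Every other vertex v has e(v)<f(v). Choose a directed path P_v from e(v) through v to f(v). Its interior avoids Q.

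Take a thin disc Δ around Q. Its boundary splits into two *sides*, each running along Q. Close the part of P_v outside Δ by an arc inside Δ, obtaining a closed curve γ_v. Colour v by the mod 2 homology class of γ_v, and by the sides on which P_v leaves and re-enters Δ. This uses at most 4·2^g further colours.

Fix one of these colours. Call a pair (a,b) of that colour

- *nested* if e(a)<e(b)<f(b)<f(a), and
- *overlapping* if e(a)<e(b)<f(a)<f(b).

Suppose that the paths P_a and P_b of such a pair share a vertex w. Since e(b)⇝w and e(a)<e(b), the vertex w does not reach a. So a⇝w⇝f(b), which is impossible for a nested pair. For an overlapping pair, w⇝f(a) and f(a)<f(b) show that b does not reach w. Hence a⇝w⇝b.

If P_a and P_b are disjoint, the mod 2 intersection number of γ_a and γ_b is 1 exactly when their ends alternate on ∂Δ. This number depends only on the colour. If the two sides recorded by the colour agree, overlapping pairs alternate and nested pairs do not. If the sides differ, the opposite holds. So the colour cannot contain both a nested pair with disjoint paths and an overlapping pair with disjoint paths.

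Suppose the colour contains a nested pair. Its paths are disjoint, so every overlapping pair has intersecting paths and satisfies a⇝b. The relation "e(a)<e(b) and f(a)<f(b)" then has the required properties.

Suppose it contains no nested pair. Then f(a)≤e(b) defines an interval order in which no element is incomparable with all members of a three-element chain. Such an order is a semiorder, and semiorders have dimension at most 3 [14]. So the test itself is simple on this colour. ∎

We now bound the complexity of reachability in a digraph G as in Theorem 3. The condition a⇝v⇝b is simple for a fixed vertex v. So we may delete the k exceptional vertices, and assume that G is connected and has Euler genus at most g.

Unfold G and define R_i as in Section 7. Again R₀ is simple. For i≥1, let G_i be obtained from G[S_{i+1}] by contracting S_{i−1} to a vertex s. By Lemma 8, it suffices to bound the complexity of reachability in each G_i.

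For even i, the vertex s reaches all of L_i, and every vertex of L_{i+1} reaches L_i. For odd i, the same holds with edges reversed. So G_i has a spanning tree rooted at s in which every path to the root is the union of at most two directed paths.

We use the standard tree–cotree decomposition [6]. For any rooted spanning tree of a graph cellularly embedded in a surface of Euler genus g′>0, there are g′ non-tree edges which, together with the tree paths from their ends to the root, cut the surface into a disc. Hence G_i becomes planar after deleting the vertices of at most 4g directed paths.

Reachability in G_i is the union of reachability in this planar remainder and the relations that Lemma 15 gives for the deleted paths. It therefore has bounded complexity. Lemma 4 gives the bound on Boolean dimension.

The labeling statement follows as in Corollary 2, because the class of graphs in Theorem 3 is closed under minors. ∎

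We do not settle whether Boolean dimension is bounded for every proper minor-closed class of cover graphs, a possibility raised in [7].
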